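\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\vp}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\codim}{\operatorname{codim}}

\begin{document}

\title[Integrability of push-forward measures]
{Geometric criterion for integrability of push-forward measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

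\keywords{push-forward measure, integrability exponent, fibred power,
vertical component, jet space, semicontinuity}

\begin{abstract}
We describe, in terms of fibre dimension, how singular the image of a smooth
measure under a holomorphic mapping $\vp$ can be. For an integer $s$, the density
of the image fails to be in $L^s$ precisely when the $s$-fold fibred power of some
jet mapping of $\vp$ has a vertical component. Our main theorem extends this
criterion to all real exponents. It solves three problems of Glazer, Hendel and
Sodin, in arbitrary dimensions of source and target: the critical exponent has a
purely geometric formula, it is lower semicontinuous in families, and, for a
morphism defined over $\Q$, its complex value is the least of its non-Archimedean
values.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
\label{sec:intro}

The image of a smooth measure under a mapping has a density that records the
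volumes of the fibres. This density may blow up at the critical values, and the
rate at which it does so is an invariant of the singularities of the mapping.
Our purpose is to compute this analytic invariant by counting dimensions.

Let $F$ be a local field of characteristic zero, and let $\vp:X\to Y$ be an
analytic mapping of $F$-manifolds of pure dimensions $d$ and $n\geq1$. We always
assume that $\vp$ is \emph{generically submersive}; i.e., a submersion on a dense
open set. Fix smooth positive measures $\mu_X$, $\mu_Y$. For a relatively compact
open set $U\subset X$, write $\vp_*(\mu_X|_U)=\rho_U\,\mu_Y$. We say that $\vp$
\emph{is $L^p$ at} $x\in X$ if $\rho_U\in L^p$ for some neighbourhood $U$ of $x$.
The following is the case of integer exponents in our main result,
Theorem~\ref{thm:main}. (See \S\ref{subsec:vert} for the terminology.)

\begin{theorem}
\label{thm:integer}
Let $F=\C$ and let $s\geq2$ be an integer. Then $\vp$ fails to be $L^s$ at $x$ if
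and only if, for some $m$, the $s$-fold fibred power of the jet mapping
$\vp_m:X_m\to Y_m$ has a vertical component at the diagonal point given by the
constant jet at $x$.
\end{theorem}

The idea comes from the flatness criterion of Adamus, Bierstone and Milman
\cite{ABM}, which has its roots in \cite{Au}, \cite{K} and \cite{GK}: a morphism
to an $n$-dimensional manifold is flat exactly when its $n$-fold fibred power has
no vertical components. A defect of the fibres is multiplied by $s$ in the
$s$-fold fibred power, while the target stays the same, so the defect must
eventually produce a component. We apply this principle, in the form that
concerns fibre dimension (\cite{A}, \cite[\S4]{ABM}), to all the jet mappings of
$\vp$. The resulting inequalities make sense for a real number $s$ of factors,
and they turn out to determine the \emph{integrability exponent}
\[
\eps(\vp;x):=\sup\{\eps\geq0:\ \vp\text{ is }L^{1+\eps}\text{ at }x\},
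\qquad \eps(\vp):=\inf_{x\in X}\eps(\vp;x).
\]

This exponent was introduced by Glazer, Hendel and Sodin \cite{GHS}, who denote
it $\epsilon_\star$. They computed it when $n=1$ and when $n=d$, where it reduces
to a log canonical threshold. In the intermediate dimensions, they estimated it
by means of the Jacobian ideal. For algebraic $\vp$, they also characterized
$\eps(\vp_\C)=\infty$ by flatness with semi-log canonical fibres. (Boundedness of
the density corresponds to flatness with rational singularities of the fibres
\cite{AA}, \cite{Re}.) In \cite[\S1.3.1]{GHS}, they state three problems: to find
an algebro-geometric formula for the exponent, to prove that it is lower
semicontinuous in algebraic families, and to decide whether its complex and
non-Archimedean versions agree. Corollary~\ref{cor:formula} and
Theorem~\ref{thm:div} below solve the first. The next two theorems solve the
others.

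\begin{theorem}
\label{thm:semi}
\begin{enumerate}
\item Let $\pi:\cX\to T$ and $\cY\to T$ be smooth morphisms of complex algebraic
varieties, of relative dimensions $d$ and $n$. Let $\Phi:\cX\to\cY$ be a morphism
over $T$ such that every $\Phi_\tau:\cX_\tau\to\cY_\tau$ is generically
submersive. Then $x\mapsto\eps(\Phi_{\pi(x)};x)$ takes finitely many values and
is lower semicontinuous in the Zariski topology.
\item Let $\vp$ and $\psi^{(1)},\psi^{(2)},\dots$ be generically submersive
holomorphic germs $(\C^d,0)\to\C^n$. If each Taylor coefficient of $\psi^{(k)}$
converges to that of $\vp$, then $\liminf_k\eps(\psi^{(k)};0)\geq\eps(\vp;0)$.
\end{enumerate}
\end{theorem}

For $n=1$ and $n=d$, Theorem~\ref{thm:semi} amounts to semicontinuity of the
complex singularity exponent, due to Varchenko \cite{V2} and Demailly--Koll\'ar
\cite{DK}. Its real analogue is false already for $n=1$ \cite{V1}.

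\begin{theorem}
\label{thm:fields}
Let $\vp:X\to Y$ be a generically smooth morphism of smooth varieties over $\Q$.
Then $\eps(\vp_F)\geq\eps(\vp_\C)$ for every local field $F$ of characteristic
zero, and there is a number field $L$ such that equality holds whenever $L$
embeds in $F$. In particular,
\[
\eps(\vp_\C)=\min\{\eps(\vp_F):\ F\text{ non-Archimedean}\},
\]
and the minimum is attained at $F=\Q_\ell$ for a set of primes $\ell$ containing
a set of positive density. Moreover, if $x\in X(\overline{\Q})$, then
$\eps(\vp_\C;x)=\eps((\vp|_U)_\C)$ for every sufficiently small Zariski
neighbourhood $U$ of $x$.
\end{theorem}

This answers \cite[Question\,1.14]{GHS} affirmatively.

\begin{remark}
Theorem~\ref{thm:semi} allows one to bound the exponent from below by
degeneration. For example, give positive integer weights to the coordinates of
$\C^d$, and replace each component of a germ $\vp:(\C^d,0)\to(\C^n,0)$ by its
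part of lowest weight. If the resulting mapping $\psi$ is generically
submersive, then $\eps(\vp;0)\geq\eps(\psi;0)$, because $\psi$ is a limit of
germs that differ from $\vp$ by linear changes of coordinates.
\end{remark}

\subsection{Vertical components in jet spaces}
\label{subsec:vert}
Let $F=\C$. For $m\geq1$, let $X_m$ denote the manifold of arcs $\gamma(t)$ in
$X$ modulo $t^m$. Thus $X_1=X$ and $\dim X_m=md$. (Our index exceeds the
customary one by $1$.) Composition with $\vp$ defines the \emph{jet mapping}
$\vp_m:X_m\to Y_m$. We write $x_m\in X_m$ for the constant jet at $x$.

As in \cite{ABM}, a local irreducible component (isolated or embedded) of the
source of a morphism is called \emph{vertical} if a small representative of it
has nowhere-dense image.

\begin{definition}
For $j\geq1$, the \emph{$j$th jump locus} of $\vp_m$ is
\[
A_{m,j}:=\{\gamma\in X_m:\ \dim_\gamma\vp_m^{-1}(\vp_m(\gamma))\geq m(d-n)+j\}.
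\]
It is a closed analytic subset of $X_m$. Let $c_{m,j}(x)$ denote its codimension
at $x_m$, with $c_{m,j}(x)=\infty$ if $x_m\notin A_{m,j}$.
\end{definition}

By Proposition~\ref{prop:vertical} below, the $s$-fold fibred power of $\vp_m$
has no vertical component at $(x_m,\dots,x_m)$ if and only if
$c_{m,j}(x)>(s-1)j$ for all $j$.

\begin{example}
Let $\vp(x)=x^2$ on $\C$. The density is inversely proportional to the distance
from the origin, so $\vp$ is $L^p$ at $0$ exactly for $p<2$. Since $\vp$ is flat,
none of its own fibred powers has a vertical component. But
$\vp_2(x_0,x_1)=(x_0^2,2x_0x_1)$ contracts the line $x_0=0$. Hence
$c_{2,1}(0)=1$, and the fibred square of $\vp_2$ has a vertical component.
\end{example}

\subsection{Main results}

\begin{theorem}
\label{thm:main}
Let $\vp:X\to Y$ be a generically submersive holomorphic mapping of complex
manifolds, let $x\in X$, and let $1<p<\infty$ be a real number. Then $\vp$ is
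$L^p$ at $x$ if and only if
\[
c_{m,j}(x)>(p-1)j\qquad\text{for all }m,j\geq1.
\]
\end{theorem}

\begin{corollary}
\label{cor:formula}
We have
\[
\eps(\vp;x)=\min_{m,j\geq1}\frac{c_{m,j}(x)}{j}\,.
\]
In particular, $\eps(\vp;x)$ is either rational or infinite.
\end{corollary}

For algebraic mappings, there is a second formula, valid over every local field
of characteristic zero. Let $\omega_X$, $\omega_Y$ denote local nonvanishing forms
of top degree on $X$, $Y$. Let $h:X'\to X$ be a birational morphism with $X'$
smooth, and let $E\subset X'$ be a smooth prime divisor. Let $\alpha(E)$ and
$\beta(E)$ be the orders of vanishing along $E$ of $h^*\omega_X$ and
$(\vp h)^*\omega_Y$, as sections of $\Omega^d_{X'}(\log E)$ and
$\Omega^n_{X'}(\log E)$, respectively. Thus $\alpha(E)$ is the log discrepancy
of $E$.

\begin{theorem}
\label{thm:div}
Let $\vp:X\to Y$ be a generically smooth morphism of smooth varieties over a
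field $k$ of characteristic zero. There are a proper birational morphism
$h:X'\to X$, with $X'$ smooth, and finitely many smooth prime divisors
$E_i\subset X'$ with $\beta(E_i)>\alpha(E_i)$, such that
\[
\eps(\vp_F;x)=\min\left\{\frac{\alpha(E_i)}{\beta(E_i)-\alpha(E_i)}:\
x\in h(E_i(F))\right\}
\]
for every local field $F\supset k$ and every $x\in X(F)$. (Here
$\min\varnothing=\infty$.)
\end{theorem}

Theorem~\ref{thm:div} does not by itself explain semicontinuity, since $h$
cannot be expected to specialize in a family. The jump loci do specialize, and
this is the reason for passing to fibre dimension. They also show that the
exponent is nearly determined by a Taylor polynomial. Put
$\delta(\vp;x):=\eps(\vp;x)/(1+\eps(\vp;x))$, with $\delta=1$ if $\eps=\infty$.

\begin{theorem}
\label{thm:trunc}
Let $\vp,\psi:(\C^d,0)\to\C^n$ be generically submersive holomorphic germs. If
$\vp-\psi$ vanishes to order at least $N\geq1$ at $0$, then
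$|\delta(\vp;0)-\delta(\psi;0)|\leq d/N$.
\end{theorem}

Finally, as in the flatness criterion, a single power suffices to test all the
others.

\begin{corollary}
\label{cor:test}
For every $d$, there is an integer $s(d)$ with the following property. If a
generically submersive holomorphic mapping of a $d$-dimensional manifold is
$L^{s(d)}$ at a point, then it is $L^p$ there for all $p<\infty$.
\end{corollary}

In contrast with \cite{ABM}, the number of factors cannot be bounded in terms of
the target. If $e_1,e_2,\dots$ is Sylvester's sequence $2,3,7,43,\dots$, then
$x_1^{e_1}+\dots+x_d^{e_d}$ is $L^p$ at $0$ exactly for $p<e_1\cdots e_d$, by
\cite[Thm.\,1.2]{GHS} and Corollary~\ref{cor:formula}.

We owe several further ideas to earlier work. The ratio of a codimension to a
jump in fibre dimension appears in the study of fibred powers by Kwieci\'nski and
Tworzewski \cite{KT}. The use of jets to compute thresholds and to prove their
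semicontinuity is due to Musta\c t\u a \cite{Mu2}, and the correspondence between
divisors and families of arcs comes from \cite{ELM}. For algebraic mappings,
Theorem~\ref{thm:integer} is close to what one obtains by applying \cite{Mu1} and
\cite{AA} to the fibred power; the problems above, however, require non-integer
exponents. Glazer and Hendel \cite{GH} studied jet mappings through the largest
dimension of their fibres, whereas we need the size of every jump locus. The
passage from polynomials to germs by truncation follows \cite{DK}.

The main theorem is proved in Section~\ref{sec:proof} by a cycle of three
implications. Monomialization provides finitely many pairs of integers
$(\alpha,\beta)$, and inequalities between them imply integrability
(Section~\ref{sec:charts}). Integrability bounds the codimension of every subvariety of
a jet space in terms of the codimension of its image. In turn, each pair with
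$\beta>\alpha$ produces a jump locus (Section~\ref{sec:vertical}).

\begin{proof}[Proof of Theorem~\ref{thm:fields}]
Apply Theorem~\ref{thm:div} with $k=\Q$. It shows that $\eps(\vp_F)$ is the least
of the ratios $\alpha(E_i)/(\beta(E_i)-\alpha(E_i))$ for which
$E_i(F)\neq\varnothing$. For $F=\C$, every $i$ occurs; hence
$\eps(\vp_F)\geq\eps(\vp_\C)$. If there are no $E_i$, take $L=\Q$. Otherwise, let
$L$ be the residue field of a closed point of a divisor $E_i$ of least ratio.
Equality holds if $L$ embeds in $F$; in particular, if $F=\Q_\ell$ and $\ell$
splits completely in $L$. Such primes have positive density, by Chebotarev's
theorem. For the last assertion, take $U$ disjoint from those closed sets
$h(E_i)$ that do not contain $x$.
\end{proof}

\section{Jet spaces and generic rank}
\label{sec:jets}

We collect here the elementary facts to be used below. Put $\OO:=\C[[t]]$. If
$X\subset\C^d$ and $Y\subset\C^n$ are open, then $X_m$ is the set of vector
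polynomials $\gamma(t)$ of degree less than $m$ with $\gamma(0)\in X$. The
tangent space of $X_m$ at the jet of an arc $\gamma$ is $\OO^d/t^m\OO^d$. The
differential of $\vp_m$ there is induced by the Jacobian matrix
\[
\vp'(\gamma(t)):\OO^d\to\OO^n.
\]
In particular, $\vp_m$ is generically submersive.

The submodule of $\OO^k$ generated by the columns of a matrix has colength (i.e.,
codimension over $\C$) equal to the least order of a $k\times k$ minor. A
submodule of colength at most $m$ contains $t^m\OO^k$.

The fibre dimension of a holomorphic mapping is upper semicontinuous in the
analytic Zariski topology (Cartan--Remmert). The \emph{rank} of a holomorphic
mapping on an irreducible analytic set is its generic rank on the regular locus.
The rank does not increase on passing to an irreducible analytic subset. For both
statements, see \cite[\S V.3]{Loj}.

For an irreducible analytic germ $Z\subset X_m$ at $x_m$, put
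\[
a(Z):=md-\dim Z,\qquad b(Z):=mn-\operatorname{rank}(\vp_m|_Z).
\]
We think of $b(Z)$ as the codimension of the image of $Z$, although the image
need not be analytic. Then
\begin{equation}
\label{eq:mono}
Z'\subset Z\ \Longrightarrow\ b(Z')\geq b(Z).
\end{equation}

Over any local field $F$, we normalize the absolute value so that multiplication
by $t$ scales Haar measure by $|t|$. For $F=\C$, this is the square of the usual
modulus. A form $\omega$ of top degree defines a measure $|\omega|$. All our
questions are local, so we take $\mu_X=|\omega_X|$ and $\mu_Y=|\omega_Y|$. Given
$1<p<\infty$, we write
\[
\kappa:=1-1/p,\qquad\text{so that}\qquad \kappa/(1-\kappa)=p-1.
\]

We will use the following \emph{uniform finiteness}. If $f$ is an analytic
mapping of manifolds of the same dimension and $K$ is compact, then the number of
points of $K\cap f^{-1}(y)$ at which $f$ is a local isomorphism is bounded
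independently of $y$. This is a standard property of subanalytic families; see
\cite[Thm.\,3.14]{BM} for $\R$ and $\C$, and \cite{DD} for non-Archimedean $F$.
In the latter case, our theorems require it only for algebraic mappings, where it
is a bound by the degree.

\section{Logarithmic charts and families of arcs}
\label{sec:charts}

In this section, $F$ is any local field of characteristic zero.

\begin{definition}
\label{def:chart}
A \emph{logarithmic chart} for $\vp$ at $x$ is an analytic mapping $h:P\to X$ of
a polydisc about $0\in F^d$, with $h(0)=x$, together with integers $0\leq r\leq d$
and $\alpha_i\geq1$, $\beta_i\geq0$ ($1\leq i\leq r$), such that
\begin{equation}
\label{eq:chart}
h^*\omega_X=u^\alpha e\,\lambda_1\wedge\dots\wedge\lambda_d,\qquad
(\vp h)^*\omega_Y=u^\beta\sum_{\#I=n}e_I\lambda_I.
\end{equation}
Here $\lambda_i=du_i/u_i$ for $i\leq r$, $\lambda_i=du_i$ for $i>r$, and
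$\lambda_I=\bigwedge_{i\in I}\lambda_i$. The functions $e$, $e_I$ are analytic,
and $e$ and at least one $e_I$ vanish nowhere. We call the $(\alpha_i,\beta_i)$
the \emph{pairs} of the chart.

A \emph{logarithmic atlas} at $x$ is a finite set of such charts, each with a
compact set $K\subset P$, such that the sets $h(K)$ cover a neighbourhood of $x$
up to a set of measure zero.
\end{definition}

\begin{definition}
\label{def:model}
A \emph{logarithmic model} of an algebraic morphism $\vp$ consists of a proper
morphism $h:X'\to X$ with $X'$ smooth, a simple normal crossings divisor
$D=\sum E_i$, and integers $\alpha_i$, $\beta_i$, such that:
\begin{enumerate}
\item $h$ maps $X'\setminus D$ isomorphically onto a dense open subset of $X$;
\item $h^*\omega_X$ and $(\vp h)^*\omega_Y$ are nowhere-vanishing local sections
of the vector bundles $\Omega^d_{X'}(\log D)(-\sum\alpha_iE_i)$ and
$\Omega^n_{X'}(\log D)(-\sum\beta_iE_i)$, respectively.
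\end{enumerate}
The $E_i$ are smooth, but we allow them to be disconnected. Models are then
preserved by extension of the ground field.
\end{definition}

\begin{proposition}
\label{prop:exist}
\begin{enumerate}
\item A generically smooth morphism of smooth varieties over a field of
characteristic zero has a logarithmic model.
\item A logarithmic model over $F$ gives, at each $x\in X(F)$, a logarithmic
atlas whose pairs are the $(\alpha_i,\beta_i)$ such that $x\in h(E_i(F))$.
\item A generically submersive holomorphic mapping has a logarithmic atlas at
every point.
\end{enumerate}
\end{proposition}

\begin{proof}
For (1), we can assume that $X$ and $Y$ are irreducible. We apply the weak
toroidalization theorem \cite[Thm.\,1.1]{ADK} (cf.\ \cite{AK}) to $\vp$ and its
critical locus. It provides proper birational morphisms $h:X'\to X$ and
$g:Y'\to Y$ from smooth varieties, simple normal crossings divisors
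$D\subset X'$ and $\Delta\subset Y'$, and a toroidal morphism
$\psi:(X',D)\to(Y',\Delta)$ with $g\psi=\vp h$. Moreover, $h$ embeds
$X'\setminus D$ as an open subset of the complement of the critical locus.

Over the algebraic closure, $\psi$ is given formally at each point by $n$
monomials with linearly independent exponents. Since the characteristic is zero,
a local generator $\sigma$ of $\Omega^n_{Y'}(\log\Delta)$ therefore pulls back to
a nowhere-vanishing section of $\Omega^n_{X'}(\log D)$. Write
$g^*\omega_Y=G\sigma$, with $G$ regular. The function $G\circ\psi$ has no zeros
outside $D$, because $\vp h$ is smooth there. The Jacobian determinant of $h$ has
no zeros outside $D$ either. This proves (1).

For (2), local coordinates adapted to $D$ give a logarithmic chart at each
$F$-point of $h^{-1}(x)$. The mapping $X'(F)\to X(F)$ is proper. So finitely many
compact polydiscs in these charts cover the preimage of a neighbourhood of $x$.
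We add, for each $i$ with $x\in h(E_i(F))$, a chart centred on $E_i$.

For (3), we use Cutkosky's local monomialization theorem \cite[\S1]{Cu} (see also
\cite{BB}), again applied to $\vp$ and its critical locus. It provides finitely
many commutative squares $g\psi=\vp h$ of mappings of complex manifolds, where
$g$ and $h$ are composites of local blowings-up. It also provides compact subsets
of the sources of the $h$ whose images cover a neighbourhood of $x$. Locally, in
suitable coordinates $w$ on the source, $\psi$ is given by $n$ monomials with
independent exponents, and, outside $\{w_1\cdots w_d=0\}$, $h$ is an open
embedding that avoids the critical locus. The computation in (1) gives
\eqref{eq:chart} at each point over $x$, and we conclude by compactness as in
(2).
\end{proof}

\begin{lemma}
\label{lem:upper}
If $\alpha_i>\kappa\beta_i$ for all the pairs of a logarithmic atlas at $x$, then
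$\vp$ is $L^p$ at $x$.
\end{lemma}

\begin{proof}
Near $x$, the measure $\mu_X$ is dominated by the sum of the images of the
measures $|h^*\omega_X|$ on the compact sets $K$. It is therefore enough to treat
one chart. After rescaling, we can assume that $|u_i|\leq1$ on $K$. Fix $q>1$ in
$|F^\times|$. For $\nu\in\N^r$, put
\[
S_\nu:=\{u\in K:\ q^{-\nu_i-1}<|u_i|\leq q^{-\nu_i},\ i\leq r\}.
\]
Let $\rho_\nu$ be the density of the image under $\vp h$ of the restriction of
$|h^*\omega_X|$ to $S_\nu$. Below, $C$ denotes constants independent of $\nu$.
The sets $S_\nu$ have bounded volume for
$|\lambda_1\wedge\dots\wedge\lambda_d|$, so that
\[
\|\rho_\nu\|_1\leq Cq^{-\alpha\cdot\nu}.
\]

Choose $I$ such that $e_I$ vanishes nowhere, and let $J$ be its complement. The
mapping $f=(\vp h,u_J):P\to Y\times F^{d-n}$ satisfies
\[
f^*(\omega_Y\wedge\lambda_J)
=\pm u^\beta e_I\,\lambda_1\wedge\dots\wedge\lambda_d.
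\]
Hence $f$ is a local isomorphism at each point of $S_\nu$. By uniform finiteness,
the image under $f$ of our measure on $S_\nu$ is at most
$Cq^{(\beta-\alpha)\cdot\nu}|\omega_Y\wedge\lambda_J|$. It is carried by
$Y\times u_J(S_\nu)$, and $u_J(S_\nu)$ has bounded volume for $|\lambda_J|$.
Projecting to $Y$, we get
\[
\|\rho_\nu\|_\infty\leq Cq^{(\beta-\alpha)\cdot\nu}.
\]
Therefore
$\|\rho_\nu\|_p\leq\|\rho_\nu\|_1^{1-\kappa}\|\rho_\nu\|_\infty^{\kappa}
\leq Cq^{-(\alpha-\kappa\beta)\cdot\nu}$, and the sum over $\nu$ converges.
\end{proof}

For the converse, we test the density against arcs. A \emph{family of arcs} is a
germ of an analytic mapping $\Gamma:(F^k\times F,0)\to X$; we write
$\Gamma_t(z)=\Gamma(z,t)$. Let $\alpha(\Gamma)$ and $\beta(\Gamma)$ be the
exponents of the largest powers of $t$ dividing $\Gamma_t^*\omega_X$ and
$(\vp\Gamma_t)^*\omega_Y$, respectively. These are forms in $z$ alone, with $t$
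as a parameter. If $\alpha(\Gamma)$ is finite, then so is $\beta(\Gamma)$, since
$\vp$ is generically submersive.

\begin{lemma}
\label{lem:arcs}
Suppose that $\rho_U\in L^p$, $\Gamma(0,0)\in U$ and $\alpha(\Gamma)<\infty$.
Then $\alpha(\Gamma)\geq\kappa\beta(\Gamma)$, and the inequality is strict if
$\beta(\Gamma)>0$.
\end{lemma}

\begin{proof}
Write $\alpha=\alpha(\Gamma)$, $\beta=\beta(\Gamma)$. Choose $z_0$, with
$\Gamma(z_0,0)\in U$, such that $t^{-\alpha}\Gamma_t^*\omega_X$ and
$\theta:=t^{-\beta}(\vp\Gamma_t)^*\omega_Y$ are both nonzero at $(z_0,0)$. Let
$B$ be a small compact polydisc about $z_0$. For small $t\neq0$, the set
$S_t:=\Gamma_t(B)$ lies in $U$.

On some $d$-dimensional coordinate slice through $z_0$, the Jacobian determinant
of $\Gamma_t$ is $t^\alpha$ times a unit. Apply uniform finiteness to
$(z,t)\mapsto(\Gamma_t(z),t)$, with $z$ in this slice. We obtain $c>0$ such that
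\begin{equation}
\label{eq:lower}
\mu_X(S_t)\geq c\,|t|^\alpha.
\end{equation}

Near $(z_0,0)$, the form $\theta$ is nonzero. For $t\neq0$, it is decomposable
and its kernel is the involutive distribution $\ker d(\vp\Gamma_t)$. By
continuity, $\ker\theta$ is an involutive subbundle, of corank $n$ in the
$z$-directions, on a full neighbourhood of $(z_0,0)$. By the Frobenius theorem,
there are local coordinates $(w,w',t)$, with $w\in F^n$, in which $\vp\Gamma$ is
independent of $w'$. Write $\vp\Gamma=\Psi(w,t)$. The Jacobian determinant of
$\Psi$ with respect to $w$ is $t^\beta$ times a unit. Hence
$\mu_Y(\vp(S_t))\leq C|t|^\beta$.

By H\"older's inequality,
\[
c\,|t|^\alpha\ \leq\ \int_{\vp(S_t)}\rho_U\,d\mu_Y\ \leq\
(C|t|^{\beta})^\kappa\Big(\int_{\vp(S_t)}\rho_U^p\,d\mu_Y\Big)^{1/p}.
\]
If $\beta>0$, the last integral tends to $0$ with $t$, so that
$\alpha>\kappa\beta$. If $\beta=0$, there is nothing to prove.
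\end{proof}

\begin{proposition}
\label{prop:atlas}
Given a logarithmic atlas at $x$, the mapping $\vp$ is $L^p$ at $x$ if and only
if $\alpha_i>\kappa\beta_i$ for all its pairs. Consequently,
\begin{equation}
\label{eq:pairs}
\eps(\vp;x)=\min_{\beta_i>\alpha_i}\frac{\alpha_i}{\beta_i-\alpha_i}\,.
\end{equation}
\end{proposition}

\begin{proof}
Sufficiency is Lemma~\ref{lem:upper}. By \eqref{eq:chart}, the family
$\Gamma(z,t)=h(z_1,\dots,tz_i,\dots,z_d)$ has $\alpha(\Gamma)=\alpha_i$ and
$\beta(\Gamma)=\beta_i$, so necessity follows from Lemma~\ref{lem:arcs} and
$\alpha_i\geq1$. Finally, $\alpha_i>\kappa\beta_i$ is equivalent to
$\alpha_i>(p-1)(\beta_i-\alpha_i)$.
\end{proof}

Theorem~\ref{thm:div} follows at once. Take a logarithmic model over $k$, keep
the irreducible components of $D$ for which $\beta_i>\alpha_i$, and apply
Proposition~\ref{prop:exist}(2) and \eqref{eq:pairs}.

\section{Vertical components and jumps of fibre dimension}
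\label{sec:vertical}

From now on, $F=\C$. We first determine how many factors are needed for a jump in
fibre dimension to produce a vertical component (cf.\ \cite[\S4]{ABM},
\cite{KT}). We then compare the jump loci of the $\vp_m$ with the invariants of
Section~\ref{sec:charts}.

Let $f:M\to M'$ be a generically submersive holomorphic mapping of manifolds, with
$\dim M'=N$ and $\dim M=N+r$. Let $A_j\subset M$ be the set where the fibre
dimension is at least $r+j$. Let $M^{\{s\}}$ denote the $s$-fold fibred power of
$M$ over $M'$.

\begin{proposition}
\label{prop:vertical}
Let $\xi\in M$ and $s\geq2$.
\begin{enumerate}
\item If $Z$ is an irreducible component of the germ of $A_j$ at $\xi$, then
$\dim Z-\operatorname{rank}(f|_Z)\geq r+j$.
\item $M^{\{s\}}$ has a vertical component at $(\xi,\dots,\xi)$ if and only if
$\codim_\xi A_j\leq(s-1)j$ for some $j\geq1$.
\end{enumerate}
\end{proposition}

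\begin{proof}
Let $z$ be a general point of $Z$. Near $z$, the set $A_j$ coincides with $Z$, it
is smooth, and $f|_Z$ has constant rank. The fibre of $f$ through $z$ has a local
component of dimension at least $r+j$. This component lies in $A_j$, hence in
$Z$, which proves (1).

Suppose that $j\geq1$ and $\codim Z\leq(s-1)j$. Near $(z,\dots,z)$, the fibred
power of $Z$ is a manifold $V$. By (1),
\[
\dim V\geq\dim Z+(s-1)(r+j)\geq N+sr,
\]
and $V\to M'$ has rank at most $N-j$. If $z$ is close to $\xi$, then the germ of
$V$ lies in a representative $W$ of an irreducible component of $M^{\{s\}}$ at
$(\xi,\dots,\xi)$. Suppose that $W\to M'$ has rank $N$. By Sard's theorem, some
point of $W$ lies over a regular value of $f$. At such a point, $M^{\{s\}}$ is a
manifold of dimension $N+sr$. So $\dim W\leq\dim V$, and $V$ contains an open
subset of $W$. This contradicts the bound on the rank of $V$. Thus $W$ has rank
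less than $N$, and is vertical.

Conversely, suppose that $\codim_\xi A_j>(s-1)j$ for all $j\geq1$. After
shrinking $M$, we can assume these inequalities at every point. Since $M^{\{s\}}$
is locally defined in $M^s$ by $(s-1)N$ equations, each isolated component $W$
has dimension at least $N+sr$. Let $r+j$ be the largest of the fibre dimensions
of $f$ at the $s$ coordinates of a general point of $W$. Projecting to a
coordinate where it is attained, we get
\[
\dim W\leq\dim A_j+(s-1)(r+j).
\]
If $j\geq1$, the right-hand side is less than $N+sr$. Therefore $j=0$ and
$\dim W=N+sr$. The general fibre of $W\to M'$ has dimension at most $sr$, so $W$
is not vertical. Moreover, $M^{\{s\}}$ is a local complete intersection, and
hence has no embedded components.
\end{proof}

For $f=\vp_m$, assertion (1) says that
\begin{equation}
\label{eq:jump}
b(Z)\geq a(Z)+j\qquad\text{for every component $Z$ of $A_{m,j}$ at $x_m$.}
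\end{equation}

\begin{lemma}
\label{lem:codim}
Suppose that $\vp$ is $L^p$ at $x$. Let $Z\subset X_m$ be an irreducible analytic
germ at $x_m$ with $b(Z)>0$. Then $a(Z)>\kappa\,b(Z)$.
\end{lemma}

\begin{proof}
Write $a=a(Z)$, $b=b(Z)$, and choose $U\ni x$ with $\rho_U\in L^p$. Parametrize
$Z$, near a regular point where $\vp_m|_Z$ has maximal rank, by polynomials
$\gamma_z(t)$ with $\gamma_z(0)\in U$. Consider the family of arcs
\begin{equation}
\label{eq:family}
\Gamma(z,w,t):=\gamma_z(t)+t^mw,\qquad w\in\C^d,
\end{equation}
and put $\alpha=\alpha(\Gamma)$, $\beta=\beta(\Gamma)$.

Fix a general value of $(z,w)$, and let $J:\OO^d\to\OO^n$ be the Jacobian matrix
of $\vp$ along the corresponding arc. Let $L\subset\OO^d$ be the preimage of the
tangent space of $Z$ at $\gamma_z$. It is a $\C$-subspace of codimension $a$. The
$\OO$-module $\Lambda$ generated by $L$ is also generated by the partial
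derivatives of $\Gamma$ with respect to $z$ and $w$. By the description of
colength in terms of minors,
\[
\dim\OO^d/\Lambda=\alpha,\qquad\dim\OO^n/J\Lambda=\beta.
\]
Put $c:=\dim\Lambda/L$, so that $a=\alpha+c$. The image of $JL$ in
$\OO^n/t^m\OO^n$ has codimension $b$. Hence
\[
b\ \leq\ \dim\OO^n/JL\ =\ \beta+\dim J\Lambda/JL\ \leq\ \beta+c.
\]
Now $\alpha\geq\kappa\beta$ by Lemma~\ref{lem:arcs}, and $c\geq\kappa c$. Since
$b>0$, one of $\beta$, $c$ is positive, so one of these two inequalities is
strict. Adding them, we get $a>\kappa(\beta+c)\geq\kappa b$.
\end{proof}

\begin{lemma}
\label{lem:produce}
Let $(\alpha,\beta)$ be a pair of a logarithmic chart at $x$, with
$\beta>\alpha$. Let $k\geq1$, $m=k\beta$ and $j=k(\beta-\alpha)$. Then
$c_{m,j}(x)\leq k\alpha$.
\end{lemma}

\begin{proof}
Let $h:P\to X$ be the chart, and say that the pair belongs to the coordinate
$u_1$. Let $V\subset P_m$ be the submanifold of jets along which $u_1$ has order
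exactly $k$, and $u_2,\dots,u_r$ have order $0$. (Note that $k<m$.) The zero jet
lies in the closure of $V$.

At $\gamma\in V$, the tangent space of $V$ is $\Lambda/t^m\OO^d$, where
$\Lambda=t^k\OO\oplus\OO^{d-1}$. The vector fields dual to
$\lambda_1,\dots,\lambda_d$, evaluated along $\gamma$, form a basis of $\Lambda$.
By \eqref{eq:chart}, the images of $\Lambda$ under the Jacobian matrices of $h$
and $\vp h$ have colengths $k\alpha$ and $k\beta$, respectively. Both numbers are
at most $m$. Therefore $h_m|_V$ and $\vp_m\circ h_m|_V$ have constant ranks
$md-k\alpha$ and $mn-k\beta$.

By the rank theorem, $h_m$ maps a neighbourhood of $\gamma$ in $V$ onto a
submanifold of $X_m$ of codimension $k\alpha$. On this submanifold, the fibres of
$\vp_m$ have dimension $m(d-n)+j$; so it lies in $A_{m,j}$. As $\gamma$ tends to
the zero jet, $h_m(\gamma)$ tends to $x_m$. The assertion follows by
semicontinuity of the local dimension of $A_{m,j}$.
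\end{proof}

\section{Proof of the main theorem and its consequences}
\label{sec:proof}

\subsection{Proof of Theorem~\ref{thm:main}}
Suppose first that $\vp$ is $L^p$ at $x$. Let $Z$ be a component of $A_{m,j}$ at
$x_m$. By \eqref{eq:jump} and Lemma~\ref{lem:codim},
$a(Z)>\kappa(a(Z)+j)$; i.e., $a(Z)>(p-1)j$. Thus $c_{m,j}(x)>(p-1)j$.

Conversely, assume these inequalities for all $m$ and $j$. Take a logarithmic
atlas at $x$ (Proposition~\ref{prop:exist}), and let $(\alpha,\beta)$ be one of
its pairs. If $\beta\leq\alpha$, then $\alpha>\kappa\beta$, since $\kappa<1$ and
$\alpha\geq1$. If $\beta>\alpha$, then Lemma~\ref{lem:produce} with $k=1$ gives
\[
\alpha\ \geq\ c_{\beta,\beta-\alpha}(x)\ >\ (p-1)(\beta-\alpha),
\]
and again $\alpha>\kappa\beta$. By Lemma~\ref{lem:upper}, $\vp$ is $L^p$ at $x$.
\qed

\medskip
Theorem~\ref{thm:integer} now follows from Proposition~\ref{prop:vertical}(2).
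Theorem~\ref{thm:main} also gives $\eps(\vp;x)=\inf c_{m,j}(x)/j$. If this number
is finite, choose a pair $(\alpha,\beta)$ that attains the minimum in
\eqref{eq:pairs}. By Lemma~\ref{lem:produce}, the infimum is attained at
$m=\beta$, $j=\beta-\alpha$. This proves Corollary~\ref{cor:formula}.

\subsection{Proof of Theorem~\ref{thm:trunc}}
By symmetry, it is enough to show that $\delta(\psi;0)\leq\delta(\vp;0)+d/N$. We
can assume that the right-hand side is less than $1$. By \eqref{eq:pairs},
$\delta(\vp;0)=\alpha/\beta$ for some pair of a logarithmic chart for $\vp$. Put
$m=N\beta$ and $j=N(\beta-\alpha)$. Our assumption means that $d\beta<j$.

By Lemma~\ref{lem:produce} and \eqref{eq:jump}, there is an irreducible germ
$Z\subset X_m$ at the zero jet such that $a:=a(Z)\leq N\alpha$ and
$b(Z)\geq a+j$. Let $Z'$ be a component, at the zero jet, of the intersection of
$Z$ with the linear subspace $\{\gamma\equiv0\bmod t^\beta\}$. Then
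$a(Z')\leq a+d\beta$, and $b(Z')\geq a+j$ by \eqref{eq:mono}.

On this subspace, $\vp_m$ and $\psi_m$ coincide, because $\vp-\psi$ vanishes to
order $N$. So $b(Z')$ is the same for $\psi$ as for $\vp$. By
Lemma~\ref{lem:codim}, applied to $\psi$,
\[
\delta(\psi;0)\ \leq\ \frac{a+d\beta}{a+j}\ \leq\
\frac{N\alpha+d\beta}{N\alpha+j}\ =\ \frac{\alpha}{\beta}+\frac dN\,.
\]
The second inequality holds because $d\beta<j$ and $a\leq N\alpha$. \qed

\subsection{Proof of Theorem~\ref{thm:semi}}
We begin with (1). Write $\eps(x):=\eps(\Phi_{\pi(x)};x)$. The proof is in three
steps.

\subsubsection*{Step 1. For each $c\in(0,\infty]$, the set $\{\eps<c\}$ is a
countable union of Zariski closed sets}
Let $\cX_m\to\cY_m$ be the morphism of relative jet schemes over $T$ induced by
$\Phi$. Its fibres are the fibres of the mappings $(\Phi_\tau)_m$. By Chevalley's
semicontinuity theorem, the locus $\cA_{m,j}\subset\cX_m$ where the fibre
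dimension is at least $m(d-n)+j$ is closed. The fibre of $\cA_{m,j}\to T$ over
$\tau$ is the $j$th jump locus of $(\Phi_\tau)_m$. Apply the same theorem to
$\cA_{m,j}\to T$, and restrict to the section of constant jets. It follows that
$c_{m,j}(x)$, computed for $\Phi_{\pi(x)}$, is a Zariski lower semicontinuous
function of $x\in\cX$. By Corollary~\ref{cor:formula},
\[
\{\eps<c\}=\bigcup_{m,j}\{c_{m,j}<cj\},
\]
and each set on the right is closed.

\subsubsection*{Step 2. The function $\eps$ has finitely many level sets, and
they are constructible}
By Noetherian induction, it is enough to prove this over a nonempty open subset
of $T$, assuming that $T$ is integral. The generic fibre of $\Phi$ is generically
smooth, because all the $\Phi_\tau$ are. It therefore has a logarithmic model
over the function field of $T$. After shrinking $T$, the model extends to a
proper morphism $h:\cX'\to\cX$, with $\cX'$ smooth over $T$, and a relative
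simple normal crossings divisor $\sum E_i$. After shrinking again, the conditions
of Definition~\ref{def:model} hold on every fibre, with the same integers
$\alpha_i$, $\beta_i$. By Proposition~\ref{prop:exist}(2) and \eqref{eq:pairs},
$\eps(x)$ depends only on which of the finitely many closed sets $h(E_i)$ contain
$x$.

\subsubsection*{Step 3. Conclusion}
By Step 2, $\{\eps<c\}$ is a finite union of irreducible locally closed sets. An
irreducible complex variety is not a countable union of proper closed subsets. So
each of these pieces, and hence its closure, lies in one of the closed sets of
Step 1. Thus $\{\eps<c\}$ is closed. Since $\eps$ takes finitely many values,
this proves (1).

\medskip
To prove (2), let $T_N$ be the set of generically submersive polynomial mappings
$\C^d\to\C^n$ of degree less than $N$. It is a Zariski open subset of an affine
space. Let $[\vp]_N$ denote the Taylor polynomial of $\vp$ of degree less than
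$N$. For large $N$, we have $[\vp]_N\in T_N$, because some maximal minor of the
Jacobian matrix of $\vp$ has a nonzero Taylor coefficient. Fix such an $N$, and
apply (1) to the universal family over $T_N$. For all large $k$, we get
$[\psi^{(k)}]_N\in T_N$ and
$\delta([\psi^{(k)}]_N;0)\geq\delta([\vp]_N;0)$. Two applications of
Theorem~\ref{thm:trunc} give
\[
\liminf_k\delta(\psi^{(k)};0)\geq\delta(\vp;0)-2d/N.
\]
It remains to let $N\to\infty$. \qed

\subsection{Proof of Corollary~\ref{cor:test}}
We can assume that $Y=\C^n$ and $\vp(x)=0$. Let $\mathfrak a$ be the ideal
generated by the components of $\vp$ at $x$, and let $\|\vp\|$ be the maximum of
their normalized absolute values. The log canonical threshold $c$ of
$\mathfrak a$ is the supremum of the numbers $c'$ such that $\|\vp\|^{-c'}$ is
integrable near $x$.

Suppose that $\eps(\vp;x)<\infty$. We claim that $c<n$. By
Corollary~\ref{cor:formula}, $x_m\in A_{m,1}$ for some $m$. Hence the fibre of
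$\vp_m$ through $x_m$ has a component $Z$ at $x_m$ with $a(Z)<mn$. The family
\eqref{eq:family} attached to $Z$ satisfies $\alpha(\Gamma)\leq a(Z)$ and
$\vp\Gamma\equiv0\bmod t^m$, and it can be chosen with values in any given
neighbourhood of $x$. By \eqref{eq:lower}, this neighbourhood contains sets of
measure at least a constant times $|t|^{a(Z)}$ on which $\|\vp\|\leq C|t|^m$.
Therefore $c\leq a(Z)/m<n$.

Log canonical thresholds of ideals on smooth $d$-dimensional varieties satisfy
the ascending chain condition \cite[Thm.\,1.1]{dFEM}. So there is $\eta>0$,
depending only on $d$, such that none of them lies in an interval $(n-\eta,n)$
with $1\leq n\leq d$. By \cite[Thm.\,2.9]{DK}, $c$ is the limit of the thresholds
of the ideals $\mathfrak a+\mathfrak m_x^k$, which are generated by polynomials.
Hence $c\leq n-\eta$.

If $\vp$ is $L^p$ at $x$, then H\"older's inequality gives
$\mu_X\{\|\vp\|\leq R\}\leq CR^{n\kappa}$ near $x$, so that $c\geq n\kappa$. It
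follows that $p\leq n/\eta\leq d/\eta$. Thus any integer $s(d)>\max\{1,d/\eta\}$
has the required property. \qed

\end{document}
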